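\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\II}{\mathcal I}
\newcommand{\MM}{\mathcal M}
\newcommand{\XX}{\mathcal X}
\newcommand{\sS}{\mathsf S}
\newcommand{\sY}{\mathsf Y}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Wave packets above a flat bottom]{Global validity of the Davey--Stewartson approximation for 3D gravity water waves above a flat bottom}
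\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify the Davey--Stewartson system as the envelope equation of the 3D gravity water waves system above a flat bottom. The carrier frequency and the size of the envelope are arbitrary. The initial data need no preparation, and a packet of amplitude $\e$ may be perturbed by $\e^{1/2}$ in a Sobolev norm. If the envelope scatters and the data are integrable, then the water wave is global and scatters, and the approximation, taken with the exact linear dispersion, holds uniformly for all times.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The gravity waves system above a flat bottom}
Consider an inviscid, incompressible and irrotational fluid in the region $\{(x,y):x\in\R^2,\ -1<y<h(t,x)\}$, with unit gravity and no surface tension. Let $\psi$ be the trace of the velocity potential on the interface, and let $G(h)$ be the Dirichlet--Neumann operator. The motion is governed by
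\begin{equation}\label{ww}
\begin{cases}
\p_th=F_1:=G(h)\psi,\\[2pt]
\p_t\psi=F_2:=-h-\dfrac12|\nabla\psi|^2+\dfrac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)}.
\end{cases}
\end{equation}
With $D=-i\nabla$, its diagonal form is
\begin{equation}\label{diag}
(\p_t+i\Lambda)u=\NN(u),\qquad u=h+i\Lambda\psi,\qquad \Lambda=\sqrt{|D|\tanh|D|}.
\end{equation}

\subsection{Motivation and the main result of this paper}
Wang \cite{W1,W2} proved that small localized solutions of \eqref{ww} are global. Such solutions are linear to leading order. The basic example of nonlinear long time behavior is a wave packet of amplitude $\e$ and width $\e^{-1}$. Its energy is of order one, and the nonlinearity changes its shape at times of order $\e^{-2}$.

Fix $k\in\R^2\setminus\{0\}$ and put
\[
\omega_0=\Lambda(k),\quad c=\nabla\Lambda(k),\quad \theta=k\cdot x-\omega_0t,\quad X=\e(x-ct),\quad \tau=\e^2t.
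\]
Benney--Roskes \cite{BR} and Davey--Stewartson \cite{DS} predicted that $u\approx2\e A(\tau,X)e^{i\theta}$, where
\begin{equation}\label{DS}
i\p_\tau A+\DD A=\nu|A|^2A+(b\cdot\nabla\Phi)A,\qquad
\big(\Delta-(c\cdot\nabla)^2\big)\Phi=-\frac2{\omega_0}\,b\cdot\nabla|A|^2 .
\end{equation}
Here $\DD=\frac12\sum\p_i\p_j\Lambda(k)\,\p_{X_i}\p_{X_j}$ and, with $\sigma=\tanh|k|$,
\[
\gamma=\frac{|k|(1-\sigma^2)}{\sigma},\qquad b=k+\frac{\omega_0\gamma}2c,\qquad
\nu=\omega_0|k|^2\,\frac{9-10\sigma^2+9\sigma^4}{4\sigma^4}-\frac{\omega_0\gamma^2}2 .
\]
Since $|c|<1$, the equation for $\Phi$ is elliptic. We solve it so that $\nabla\Phi$ is a homogeneous multiplier of degree zero applied to $|A|^2$.

Define
\[
\|f\|_{\XX^s}:=\big\||D|^{-1/2}\jb D^{s+1/2}f\big\|_{L^2}.
\]
For $s\ge0$ this is a norm on $H^s\cap\dot H^{-1/2}$, in which the packet has size comparable to $\|A\|_{L^2}$.

\begin{theorem}\label{main}
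There are an integer $N$ and a number $c_0>0$ with the following property. Let $k\neq0$, let $J=[0,\tau_0]$ or $J=[0,\infty)$, and let $A\in C(J;L^2)\cap L^4(J\times\R^2)$ solve \eqref{DS} with $A(0)=A_0\in\mathcal S(\R^2)$. Let $\e>0$ be sufficiently small, depending on $k$ and $A$. Assume that the real data $(h_0,\psi_0)\in H^\infty(\R^2)$ satisfy
\begin{equation}\label{data}
\|u_0-2\e A_0(\e x)e^{ik\cdot x}\|_{\XX^{N+1}}\le\e^{1/2},\qquad u_0=h_0+i\Lambda\psi_0 .
\end{equation}

\textup{(i)} If $J=[0,\tau_0]$, then \eqref{ww} has a unique smooth solution on $[0,\tau_0\e^{-2}]$, and on this interval
\begin{equation}\label{fin}
\|u(t)-2\e A(\tau,X)e^{i\theta}\|_{H^{N-2}}\lesssim\e^{1/2}.
\end{equation}
For suitably chosen data one also has $\|h(t)-2\e\operatorname{Re}(Ae^{i\theta})\|_{L^\infty}\lesssim\e^{3/2}$.

\textup{(ii)} If $J=[0,\infty)$ and $\|u_0\|_{L^1}\le\e^{-2}$, then the solution exists for all $t\ge0$, and $e^{it\Lambda}u(t)$ converges in $H^{N-2}$ as $t\to\infty$. With $\tilde A(\tau)=e^{-i\tau\DD}A(\tau)$,
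\begin{equation}\label{glob}
\sup_{t\ge0}\Big\|u(t)-e^{-it\Lambda}\big[2\e\tilde A(\e^2t,\e x)e^{ik\cdot x}\big]\Big\|_{H^{N-2}}\lesssim\e^{c_0}.
\end{equation}
\end{theorem}

Every $A_0\in\mathcal S$ gives a solution as in (i) on each compact subinterval of its lifespan. In (ii), the hypothesis $A\in L^4$ is the usual scattering condition. We do not prove it for all solutions of \eqref{DS}, but it holds in two large data regimes.

\begin{corollary}\label{cor}
Part \textup{(ii)} applies to $A_0\in\mathcal S$ in each of the following cases.

\textup{(a)} The norm $\|e^{i\tau\DD}A_0\|_{L^4([0,\infty)\times\R^2)}$ is below a constant depending only on $k$. This gives global water waves of arbitrarily large energy.

\textup{(b)} $k=(k_1,0)$ and $A_0(X)=k_1^{1/2}q_0(k_1^{-1/2}X_1,k_1^{1/2}X_2)$, where $q_0\in\mathcal S$ is arbitrary and $k_1>0$ is sufficiently small depending on $q_0$.
\end{corollary}

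\begin{remark}
The uncorrected data $h_0=2\e\operatorname{Re}(A_0(\e x)e^{ik\cdot x})$, $\psi_0=2\e\omega_0^{-1}\operatorname{Im}(A_0(\e x)e^{ik\cdot x})$ satisfy all the hypotheses. The approximations in \eqref{fin} and \eqref{glob} differ by $O(\e^3t)$. Hence, in case (ii), the classical ansatz is valid for $t=o(\e^{-3})$, that is, until third order dispersion becomes visible. We have not optimized $N$ or $c_0$.
\end{remark}

\subsection{Previous results}
For 2D water waves, the nonlinear Schr\"odinger approximation was justified on the time scale $\e^{-2}$ by Totz--Wu \cite{TW} and Ifrim--Tataru \cite{IT} in infinite depth, and by D\"ull--Schneider--Wayne \cite{DSW} and D\"ull \cite{Du} in finite depth. Totz \cite{To} treated 3D waves in infinite depth, where there is no mean flow $\Phi$ at leading order. For 3D waves in finite depth, Craig--Schanz--Sulem \cite{CSS} proved that \eqref{DS} produces a small residual; see also \cite[Chapter 8]{L2}. To our knowledge, it was not known that true solutions follow the approximation. For the Cauchy theory of \eqref{DS} we refer to Ghidaglia--Saut \cite{GS}, and for its integrable case to Nachman--Regev--Tataru \cite{NRT}.

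Global regularity of 3D gravity waves for small localized data is due to Germain--Masmoudi--Shatah \cite{GMS} and Wu \cite{Wu} in infinite depth, and to Wang \cite{W1,W2} above a flat bottom. In infinite depth, Zheng \cite{Zh} obtained long time results and Ifrim--Pineau--Tataru \cite{IPT} obtained global results without localization. These are small data theorems, while the data \eqref{data} are not small in $L^2$.

\subsection{Main ideas and the outline of this paper}
At high frequencies we remove the cubic terms from the energy identity by the modified energy method \cite{HITW,AD}. The phase vanishes to first order when one frequency tends to zero. This is compensated by the gain of a low frequency derivative, which is the main observation of \cite{W1}. We obtain the required paralinearization, in the spirit of \cite{AM,ABZ}, from Meyer's telescoping argument \cite{My} and from analyticity in $h$.

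At low frequencies the phases are as degenerate as for the KP-II equation. We treat them by the modulation method of Hadac--Herr--Koch \cite{HHK}. Small powers of $\e$ may be lost in terms that are nonlinear in the error. No loss is allowed in the linear terms, and there we use that long waves travel faster than the packet.

As in Killip--Stovall--Visan \cite{KSV} for the Klein--Gordon equation, we follow the envelope until it has dispersed and then compare with the linear flow. On a late dyadic time interval, the increment of a time average of the profile has two parts. One is cubically small. The other is quadratically small, but disperses sooner. This closes the argument without weighted norms.

\smallskip
\noindent\textbf{Outline.} Section \ref{s2} contains notations and standard tools. Section \ref{s3} treats the Dirichlet--Neumann operator, Section \ref{s4} the paralinearization, and Section \ref{s5} the energy estimate. Parts (i) and (ii) of the theorem are proved in Sections \ref{s6} and \ref{s7}. The approximate solution is computed in the appendix.

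\section{Preliminary}\label{s2}

\subsection{Notations}
Let $\chi$ be a smooth radial function equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $S_r=\chi(D/r)$, $\Pi_r=1-S_r$, and $P_\lambda=S_\lambda-S_{\lambda/2}$ for $\lambda\in2^{\mathbb Z}$. We write $u^+=u$, $u^-=\bar u$ and $v=(h,\nabla\psi)$. The terms of degree $j$ in $\NN$ are denoted by $\NN_j$, and $\NN_2(u)=Q(u,u)$ with $Q$ symmetric and real bilinear. Define
\[
\|u\|_W=\sum_\lambda\jb\lambda^{n_0}\|P_\lambda u\|_{L^\infty},\qquad
\|u\|_\Xi=\sup_\lambda\lambda^{-1/2}\|P_\lambda u\|_{L^2}.
\]
Then $\|v\|_{W^{n_0-1,\infty}}\lesssim\|u\|_W$.

We first fix a large absolute constant $n_0$, then a small $\vartheta>0$, and then $N$ with $\vartheta(N-n_0-3)\ge10$. To a large time $T$ we associate the frequency $L=T^\vartheta$. Thus
\begin{equation}\label{tail}
\|\Pi_Lu\|_W+\|\Pi_Lu\|_{H^2}\lesssim T^{-10}\|u\|_{H^{N-1}}.
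\end{equation}
The exponent in $L^C$ depends only on $n_0$, so $L^C$ is as small a power of $T$ as we wish. Implicit constants may depend on $N$, $k$ and $A$.

We use the local theory in the following form \cite{L1,ABZ,dP}. Data in $H^\infty$, for which the depth and the Taylor coefficient have positive lower bounds, give a unique $H^\infty$ solution. It continues as long as such lower bounds persist and $\|(h,\psi)\|_{H^{10}}$ stays bounded. Since $\|\psi\|_{L^2}$ is controlled by integrating \eqref{ww}, it suffices to keep $\|u\|_W$ small and $\|u\|_{H^{N-1}}$ bounded.

\subsection{The linear flow and the $V^2$ norm}
\begin{lemma}
If $\xi_1+\xi_2+\xi_3=0$, then for all choices of signs
\begin{equation}\label{gap}
|\Lambda(\xi_1)\pm\Lambda(\xi_2)\pm\Lambda(\xi_3)|\gtrsim\prod_{j=1}^3\min(|\xi_j|,1).
\end{equation}
Moreover,
\begin{equation}\label{disp}
\|e^{-it\Lambda}P_\lambda f\|_{L^\infty}\lesssim\min\big(\lambda^2,\jb\lambda^{3/2}|t|^{-1}\big)\|f\|_{L^1}.
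\end{equation}
\end{lemma}
\begin{proof}
The function $\Lambda(r)$ is the geometric mean of $r$ and $\tanh r$, so $\Lambda''<0$ for $r>0$. Its behavior at $0$ and $\infty$ gives $\Lambda'\approx\jb r^{-1/2}$ and $-\Lambda''\approx r\jb r^{-5/2}$. If $r_3\le r_2$ are the two smallest of the $|\xi_j|$, the left side of \eqref{gap} is at least
\[
\Lambda(r_2)+\Lambda(r_3)-\Lambda(r_2+r_3)=-\int_0^{r_2}\!\!\int_0^{r_3}\Lambda''(s+s')\,ds\,ds',
\]
which proves \eqref{gap}.

For $|x|\ll|t|\Lambda'(\lambda)$, a radial integration by parts bounds the kernel in \eqref{disp} by $\lambda^2(|t|\Lambda(\lambda))^{-1}$. For other $x$, the Bessel asymptotics and van der Corput's lemma give the bound $\lambda^2(\lambda|x|)^{-1/2}(|t|\lambda^2|\Lambda''(\lambda)|)^{-1/2}$.
\end{proof}

The \emph{profile} of $u$ is $f=e^{it\Lambda}u$. On an interval $I$ put
\[
|u|_{V^2}^2=\sup_{t_0<\dots<t_n}\sum_j\|f(t_{j+1})-f(t_j)\|_{L^2}^2,\qquad \|u\|_{V^2}=\|u\|_{L^\infty L^2}+|u|_{V^2}.
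\]
Solutions given on $I$ are extended to $\R$ as free waves. Let $\II F$ be the solution of $(\p_t+i\Lambda)\II F=F$ that vanishes at the left end of $I$. By duality in $\ell^2$,
\begin{equation}\label{dual}
|\II F|_{V^2}=\sup_g\Big|\int\jb{F,g}\,dt\Big|,\qquad g=\sum_j1_{[t_j,t_{j+1})}e^{-it\Lambda}g_j,\quad\sum_j\|g_j\|_{L^2}^2\le1 .
\end{equation}
These \emph{atoms} $g$ vanish outside $I$ and satisfy $\|g\|_{V^2(\R)}\lesssim1$.

By \eqref{disp}, the Strichartz estimates hold for $1/q+1/r=1/2$, $q>2$. They transfer to right continuous functions in $V^2$ by the embedding $V^2\subset U^q$, see \cite[Section 2]{HHK}. Taking $q$ close to $2$ and using H\"older's and Bernstein's inequalities for the second norm below, we get for $\lambda\le L$ and $|I|\lesssim T$
\begin{equation}\label{str}
\|P_\lambda u\|_{L^4(\R\times\R^2)}+\|P_\lambda u\|_{L^2(I;L^\infty)}+\|P_\lambda u\|_{L^\infty L^\infty}\lesssim L^C\|P_\lambda u\|_{V^2}.
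\end{equation}

To \emph{split $u$ at modulation $m$} means to write $u=u^{lo}+u^{hi}$, where the profile of $u^{lo}$ is $\chi(D_t/m)f$. The norm $\|f(\cdot+s)-f\|_{L^2L^2}$ is at most $|s|^{1/2}|u|_{V^2}$, and also at most $|s|\|\p_tf\|_{L^2L^2}$. Hence
\begin{equation}\label{mod}
\|u^{hi}\|_{L^2L^2}\lesssim\min\big(m^{-1/2}|u|_{V^2},\ m^{-1}\|(\p_t+i\Lambda)u\|_{L^2L^2}\big),\qquad\|u^{hi}\|_{V^2}\lesssim|u|_{V^2}.
\end{equation}

\subsection{Paradifferential calculus}
A \emph{coefficient} is a map $v\mapsto\beta(v)$, defined for complex $v\in H^\infty$, which commutes with translations and has the following property. For some $n_1$ and every $n$, it is holomorphic and bounded from a small ball of $W^{n+n_1,\infty}$ to $W^{n,\infty}$. The linear parts of the coefficients used below are multipliers with smooth symbols of polynomial growth. A \emph{symbol} $p(v;x,\xi)$ of order $m$ is a holomorphic function of finitely many coefficients that belongs to $S^m_{1,0}$ in $\xi$.

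We write $\Op(p)$ for the usual quantization. The operator $T_p$ is obtained from it by inserting the cutoff $\chi(10^3\eta/\jb\xi)$, where $\eta$ is dual to $x$. Recall the following facts \cite{Me}, for symbols $p,q$ of orders $m,m'$.
\begin{itemize}
\item $T_p$ has order $m$, and $T_p^*-T_{\bar p}$ has order $m-1$.
\item $T_pT_q-T_{pq}$ has order $m+m'-1$, and order $-2$ if $p,q$ do not depend on $\xi$.
\item For $m=0,1$, the operator $\Op(p)-T_p$ maps $H^m$ to $H^4$.
\end{itemize}
The bounds are multilinear in the symbols. The number of $x$ derivatives they involve does not depend on the Sobolev index.

\begin{definition}
We write $R\in\OO^m$ if $R=R^{(0)}+R^{(1)}(v)+R^{(2)}(v)$, where $R^{(j)}$ maps $H^{s+m}$ to $H^s$ with norm $O(\|u\|_W^j)$ for all $s$ above an absolute constant. We require that $R^{(0)}$ is a multiplier in $S^m_{1,0}$, and that
\[
R^{(1)}(v)f=\iint e^{ix\cdot(\xi+\eta)}r(\eta,\xi)\cdot\hat v(\eta)\hat f(\xi)\,d\eta\,d\xi,
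\]
where $r$ is supported in $|\eta|\lesssim\jb\xi$ and
\begin{equation}\label{symb}
|\p_\eta^\alpha\p_\xi^\beta r|\lesssim\jb\eta^{C_{\alpha\beta}}\jb\xi^{m-|\beta|},\qquad C_{\alpha\beta}\text{ independent of }N\text{ and }n_0 .
\end{equation}
We call $r$ the \emph{linear symbol} of $R$.
\end{definition}

Clearly $\OO^m\OO^{m'}\subset\OO^{m+m'}$. The operators in the first two items belong to the classes of their orders. To see this, expand the symbols in $v$. The linear symbols of the errors are then differences between values at $\xi+\eta$ and at $\xi$, and Taylor's formula gives \eqref{symb}. In particular, these linear symbols vanish at $\eta=0$.

\section{Dirichlet--Neumann operator}\label{s3}

Define the traces of the velocity and the Taylor coefficient by
\[
B=\frac{G(h)\psi+\nabla h\cdot\nabla\psi}{1+|\nabla h|^2},\qquad V=\nabla\psi-B\nabla h,\qquad a=1+\p_tB+V\cdot\nabla B.
\]
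Time derivatives are computed from \eqref{ww}. For complex data, $|\nabla h|^2$ means $\nabla h\cdot\nabla h$, and similarly for $\psi$. Lannes' shape derivative formula \cite{L1} and the chain rule give
\begin{equation}\label{shape}
\begin{aligned}
dF_1(\dot h,\dot\psi)&=G(h)(\dot\psi-B\dot h)-\nabla\cdot(V\dot h),\\
dF_2(\dot h,\dot\psi)&=-\dot h-V\cdot\nabla\dot\psi+BV\cdot\nabla\dot h+B\,dF_1(\dot h,\dot\psi).
\end{aligned}
\end{equation}
All homogeneous terms of $F_1,F_2$ are built from products, $\nabla$ and $\Lambda^2$. The first ones are (see \cite{CS} and \cite[Lemma 3.4]{W1})
\begin{align}
\NN_2&=-\nabla\cdot(h\nabla\psi)-\Lambda^2(h\Lambda^2\psi)+\tfrac i2\Lambda\big[(\Lambda^2\psi)^2-|\nabla\psi|^2\big],\label{N2}\\
\NN_3&=\tfrac12\Delta(h^2\Lambda^2\psi)+\tfrac12\Lambda^2(h^2\Delta\psi)+\Lambda^2(h\Lambda^2(h\Lambda^2\psi))\notag\\
&\qquad-i\Lambda\big[\Lambda^2\psi\,\big(h\Delta\psi+\Lambda^2(h\Lambda^2\psi)\big)\big].\label{N3}
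\end{align}
Hence $Q(u,w)$ is a finite sum of terms
\begin{equation}\label{Qform}
|D|m_0(D)\big[m_1(D)u^\pm\cdot m_2(D)w^\pm\big],\qquad|\p^\alpha m_j(\xi)|\lesssim\jb\xi|\xi|^{-|\alpha|}.
\end{equation}
Finally, let
\[
\ell_0=\sqrt{(1+|\nabla h|^2)|\xi|^2-(\nabla h\cdot\xi)^2},\qquad \ell=\Lambda(\xi)^2+(1-\chi(\xi))(\ell_0-|\xi|).
\]

\begin{lemma}\label{DN}
\textup{(a)} $G(h)\psi$, $B$, $V$, $a$ and their time derivatives are coefficients.

\textup{(b)} The operator $R_G=G(h)-\Op(\ell)$ is bounded on $L^2$, uniformly and holomorphically for $h$ in a small complex ball of $W^{n,\infty}$, where $n$ is an absolute constant.

\textup{(c)} For $u,u'$ small in $W$ and $2\le j\le5$,
\begin{gather}
\big\||D|^{-1}\big(\NN_{\ge j}(u)-\NN_{\ge j}(u')\big)\big\|_{L^2}\lesssim(\|u\|_W+\|u'\|_W)^{j-1}\|u-u'\|_{H^2},\label{lip}\\
\|P_\lambda\NN(u)\|_{L^\infty}\lesssim\lambda\jb\lambda^{10-n_0}\|u\|_W^2,\qquad\|P_\lambda\NN(u)\|_{L^1}\lesssim\lambda\|u\|_{H^2}^2.\label{L1}
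\end{gather}
\end{lemma}

\begin{proof}
(a) Put $y=-1+(1+h)z$ with $0<z<1$. The potential $\varphi(x,z)$ solves
\[
\operatorname{div}(\mathsf M\nabla_{x,z}\varphi)=0,\qquad
\mathsf M=\begin{pmatrix}(1+h)I&-z\nabla h\\-z\nabla h^T&\dfrac{1+z^2|\nabla h|^2}{1+h}\end{pmatrix},
\]
with $\varphi=\psi$ at $z=1$ and $\p_z\varphi=0$ at $z=0$. Moreover,
\begin{equation}\label{flux}
G(h)\psi=(\mathsf M\nabla_{x,z}\varphi)_z\big|_{z=1}=-\nabla\cdot\int_0^1(\mathsf M\nabla_{x,z}\varphi)_x\,dz .
\end{equation}
Consider the flat problem $\Delta\phi=\operatorname{div}F$, with $\phi=0$ at $z=1$ and the natural condition at $z=0$. The map $F\mapsto\nabla_{x,z}\phi$ is bounded on $L^2_zH^s$. By Poincar\'e's inequality in $z$, it is also bounded on $L^2_zH^n$ with the weight $e^{-|x-x_0|/10}$, uniformly in $x_0$.

For $h$ small in $W^{n+1,\infty}$ we can therefore solve for $\varphi-\psi$ by a Neumann series in $\mathsf M-I$. The solution is holomorphic in the data and satisfies
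\begin{equation}\label{ell}
\begin{gathered}
\|\nabla_{x,z}\varphi\|_{L_z^2H^s}\lesssim\|\nabla\psi\|_{H^s}\qquad(0\le s\le n),\\
\sup_{x_0}\|\nabla_{x,z}\varphi\|_{L^2_zH^n(|x-x_0|<1)}\lesssim\|\nabla\psi\|_{W^{n,\infty}}.
\end{gathered}
\end{equation}
By Sobolev embedding, the integral in \eqref{flux} is a coefficient. Hence so are $G(h)\psi$, $B$, $V$ and $\p_tv$. If $\beta$ is a coefficient, then so is $\p_t\beta=d\beta(v)\p_tv$, by Cauchy's estimate.

(b) By \eqref{flux} and \eqref{ell}, we may assume that $\psi$ has frequencies $|\xi|\ge1$. Let
\[
\varphi^0=\chi(4(1-z))\Op\big(e^{(z-1)\zeta}\big)\psi,\qquad\zeta=\frac{(1+h)(\ell_0+i\nabla h\cdot\xi)}{1+|\nabla h|^2}.
\]
The vector $(i\xi,\zeta)$ is null for $\mathsf M|_{z=1}$, and $\operatorname{Re}\zeta\ge|\xi|/2$. Thus $\operatorname{div}(\mathsf M\nabla_{x,z}\varphi^0)$ has a symbol of size $\jb\xi e^{(z-1)|\xi|/4}$. This is a symbol of order $1/2$ with values in $L^2_z$, so the error is $O(\|\psi\|_{L^2})$ in $L^2_zH^{-1/2}$.

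The Neumann series now bounds $\nabla_{x,z}(\varphi-\varphi^0)$ in $L^2_zH^{1/2}$. By the equation, $\p_z(\mathsf M\nabla_{x,z}(\varphi-\varphi^0))_z$ is bounded in $L^2_zH^{-1/2}$. Hence the conormal trace of $\varphi-\varphi^0$ is bounded in $L^2$. The conormal trace of $\varphi^0$ is $\Op(\ell_0)\psi$, and $\ell-\ell_0$ decays rapidly.

(c) By \eqref{shape}, \eqref{flux} and \eqref{ell}, the family $|D|^{-1}d\NN:H^2\to L^2$ is bounded and holomorphic in $v$. Cauchy's estimate gives \eqref{lip}.

The first bound in \eqref{L1} holds because $\NN=\nabla\cdot\beta_1+i\Lambda\beta_2$, with coefficients $\beta_1,\beta_2$ that vanish to second order. For the second bound, let $\phi$ be the flat harmonic extension of $P_\lambda g$. Then
\[
\int(G(h)\psi-\Lambda^2\psi)P_\lambda g=\iint(\mathsf M-I)\nabla_{x,z}\varphi\cdot\nabla_{x,z}\phi,\qquad\|\nabla_{x,z}\phi\|_{L^\infty}\lesssim\lambda\|g\|_{L^\infty}.
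\]
We conclude by \eqref{ell} and by $\|F_2+h\|_{L^1}\lesssim\|u\|^2_{H^2}$.
\end{proof}

Note that $R_G=0$ for $h=0$. By \eqref{N2}, the part of $R_G$ that is linear in $h$ has the symbol
\begin{equation}\label{RG}
(\xi+\eta)\cdot\xi-\Lambda(\xi+\eta)^2\Lambda(\xi)^2 .
\end{equation}
It satisfies \eqref{symb} with $m=0$, because $2(\xi+\eta)\cdot\xi-2|\xi+\eta||\xi|=(|\xi+\eta|-|\xi|)^2-|\eta|^2$.

\section{Paralinearization and symmetrization of the system}\label{s4}

\subsection{A telescoping lemma}
Fix $r_0\ge1$. For a family of operators $\MM(v)$, define
\[
\MM^\natural(v)=\int_{r_0}^\infty\MM(S_rv)\,\p_rS_r\,dr .
\]
Then $I^\natural=\Pi_{r_0}$, and the fundamental theorem of calculus gives
\begin{equation}\label{tele}
F_j(h,\psi)=F_j(S_{r_0}h,S_{r_0}\psi)+(dF_j)^\natural(h,\psi).
\end{equation}

\begin{lemma}\label{meyer}
Let $m,m'\in\{0,1\}$. Let $\MM(v):H^m\to L^2$ be bounded and holomorphic on a small ball of $W^{n_0-1,\infty}$, and covariant under translations. Assume that $\MM(0)\in S^m_{1,0}$ and that the symbol of the linear part of $\MM$ satisfies \eqref{symb}. Let $p$ be a symbol of order $m'$. Then
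\[
\MM^\natural\in\OO^m,\qquad(\Op(p)\MM)^\natural-T_p\MM^\natural\in\OO^{m+m'-2}.
\]
The linear symbol of the second operator vanishes at $\eta=0$.
\end{lemma}

\begin{proof}
Let $f_r=r\p_rS_rf$ and $g_r=\MM(S_rv)f_r$. A complex translation by $y$, with $|y|\le1/r$, increases the norms of $S_rv$ and $f_r$ by a bounded factor. After shrinking the ball, covariance and Cauchy's estimate in $y$ therefore give
\[
\|g_r\|_{H^s}\lesssim r^{s+m}\|f_r\|_{L^2}\qquad\text{for all }s\ge0.
\]
By Schur's test on dyadic pieces, $\|\int g_r\,dr/r\|_{H^s}\lesssim\|f\|_{H^{s+m}}$ for $s>0$.

Next let $d_r=(\Op(p(S_rv))-T_{p(v)})g_r$. The same argument shows that each $x$ derivative of $p(S_rv)$ costs at most $r$. Hence $\|d_r\|_{H^s}\lesssim r^{s+m+m'}\|f_r\|_{L^2}$ for all $s\ge0$.

Since $n_0$ is large, $p(S_rv)-p(v)$ is $O(r^{-4})$ in the seminorms needed for boundedness into $H^4$. Also, $\Op(p(v))-T_{p(v)}$ maps $H^{m'}$ to $H^4$. Thus $\|d_r\|_{H^4}\lesssim r^{m+m'}\|f_r\|_{L^2}$. Interpolation between $H^4$ and $H^{2s-4}$ gives
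\[
\|d_r\|_{H^s}\lesssim r^{s+m+m'-2}\|f_r\|_{L^2}\qquad(s\ge4),
\]
and we sum in $r$ as before.

All these bounds hold for complex $v$, so Cauchy's estimate gives the required expansions in $v$. The linear symbol of $\MM^\natural$ is that of $\MM$ multiplied by $\int_{r_0}^\infty\chi(\eta/r)\p_r[\chi(\xi/r)]\,dr$. This factor is supported in $|\eta|\lesssim|\xi|$ and equals $1-\chi(\xi/r_0)$ for $|\eta|\ll|\xi|$. Consequently the linear symbol of the difference is supported in $|\eta|\approx|\xi|$, which gives the remaining assertions.
\end{proof}

\subsection{Symmetrization}
Let $\omega=\psi-T_Bh$ be the good unknown. For $K\ge100$ define
\[
Z_K=\jb D^N\Pi_K(h+i\Lambda\omega),\qquad Y_K=\jb D^N\Pi_K\big(T_{\sqrt a}h+iT_{\sqrt\ell}\,\omega\big).
\]
Symbols containing $\sqrt\ell$ or $\Lambda$ are cut off near $\xi=0$, which does not affect these variables. Let
\[
p=V\cdot\xi+\sqrt{a\ell}-\Lambda(\xi).
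\]
This is a real symbol of order $1$ that vanishes for $v=0$. Its even part in $\xi$ has order $1/2$.

\begin{proposition}\label{sym}
Let $K\ge10^5$, and let $u$ be a smooth solution that is small in $W$. Then
\begin{equation}\label{Yeq}
(\p_t+i\Lambda+iT_p)Y_K=RZ_{K/1000}+R'\bar Z_{K/1000}+O_{L^2}\big(\|u\|_W^4\|u\|_{L^2}\big),
\end{equation}
where $R,R'\in\jb D^N\OO^0\jb D^{-N}$ vanish for $v=0$. The linear symbol of $R$ is purely imaginary at $\eta=0$.
\end{proposition}

\begin{proof}
We use \eqref{tele} with $r_0=K/100$. Only the frequencies $|\xi|\ge K/2$ of $(h,\psi)$ enter $Y_K$, and we compute only these. The terms of degree at most $4$ in $F_j(S_{r_0}h,S_{r_0}\psi)$ have lower frequencies. The other terms are $O(\|u\|_W^4\|u\|_{L^2})$ in every $H^s$, by \eqref{lip} and complex translation. We omit them below.

Apply Lemma \ref{meyer} to \eqref{shape}, with $G(h)=\Op(\ell)+R_G$. For $|\xi|\ge K/2$ we obtain
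\begin{align*}
\p_th&=T_\ell\omega-T_V\cdot\nabla h+\OO^0(h,\psi),\\
\p_t\psi&=-h-T_V\cdot\nabla\psi+T_{BV}\cdot\nabla h+T_B\p_th+\OO^{-1}(h,\psi).
\end{align*}
The remainders act only on frequencies $|\xi|\ge r_0$. Since
\[
T_V\cdot\nabla T_B-T_{BV}\cdot\nabla-T_{V\cdot\nabla B}\in\OO^{-1},
\]
the second equation becomes
\[
\p_t\omega=-T_ah-T_V\cdot\nabla\omega+\OO^{-1}(h,\psi).
\]
Apply $T_{\sqrt a}$ and $T_{\sqrt\ell}$, and substitute $\psi=\omega+T_Bh$. For $U=T_{\sqrt a}h+iT_{\sqrt\ell}\,\omega$, the calculus gives
\[
(\p_t+T_V\cdot\nabla+iT_{\sqrt{a\ell}})U=\OO^0h+\OO^{1/2}\omega .
\]
Commuting with $\jb D^N\Pi_K$ proves \eqref{Yeq}. All errors vanish for $v=0$.

At $\eta=0$, the linear symbols of the errors from the calculus and from Lemma \ref{meyer} vanish. So do those of $B$, $a-1$, $\p_ta$ and $\nabla\cdot V$, while $\ell$ has no linear part. The only contribution is \eqref{RG}. It contributes $\Pi_K(|\xi|^2-\Lambda^4)/(2i\Lambda)$ to the linear symbol of $R$, which is imaginary.
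\end{proof}

\section{Energy estimate}\label{s5}

Fix $K_*=5|k|+1$ and $K=10^8K_*$, and define $E(t)=\|Z_K(t)\|_{L^2}$. For $u$ small in $W$,
\begin{equation}\label{Eeq}
\|\Pi_{4K}u\|_{H^{N-1}}\lesssim E\lesssim\|\Pi_{K_*}u\|_{H^{N+1}}.
\end{equation}

\begin{proposition}\label{energy}
Let $u$ be a smooth solution on $[t_0,t_1]$ that is small in $L^\infty W$. Let $M=\sup_t(E+\|\Pi_{K_*}u\|_{L^2})$. Then
\begin{equation}\label{en}
E(t_1)^2\le E(t_0)^2+C\big(\|u\|_{L^\infty W}+\|u\|_{L^2W}^2\big)M^2+CM\int_{t_0}^{t_1}\|u\|_W^4\|u\|_{L^2}\,dt.
\end{equation}
\end{proposition}

\begin{proof}
Let $Y=Y_{K/1000}$, so that $Y_K=\Pi_KY$. We have $\|Z_{K/10^6}\|_{L^2}\lesssim M$. Hence $Y-Z_{K/1000}$ and $Y_K-Z_K$ are $O(\|u\|_WM)$ in $L^2$. Call a term \emph{acceptable} if it is $O(\|u\|_W^2M^2+M\|u\|_W^4\|u\|_{L^2})$. By \eqref{Yeq}, modulo acceptable terms,
\begin{equation}\label{cub}
\frac d{dt}\|Y_K\|_{L^2}^2=\jb{H(v)Y,Y}+\operatorname{Re}\jb{H'(v)\bar Y,Y},
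\end{equation}
where $H$ and $H'$ are the parts linear in $v$ of
\[
\Pi_KR+R^*\Pi_K-i\Pi_K(T_p-T_p^*)\Pi_K\qquad\text{and}\qquad2\Pi_KR'.
\]
Their symbols satisfy \eqref{symb} with $m=0$. Here the support condition in the definition of $\OO^0$ ensures that conjugation by $\jb D^N$ does not make the exponents depend on $N$. By Proposition \ref{sym}, the symbol of $H$ vanishes at $\eta=0$.

Express $v$ in terms of $u^\pm$. We may cut off the symbols to $|\xi|,|\xi+\eta|\ge10$, because of the frequency support of $Y$. The phases of the two terms in \eqref{cub} are
\[
\Upsilon_\pm=\Lambda(\xi+\eta)-\Lambda(\xi)\mp\Lambda(\eta),\qquad\Upsilon'_\pm=\Lambda(\xi+\eta)+\Lambda(\xi)\mp\Lambda(\eta).
\]
By \eqref{gap}, $|\Upsilon_\pm|\gtrsim\min(|\eta|,1)$ and $|\Upsilon'_\pm|\gtrsim1$. Also $\Upsilon'_\pm\gtrsim|\xi|^{1/2}$ if $|\eta|\ll|\xi|$.

Divide the symbols by $i\Upsilon_\pm$ and $i\Upsilon_\pm'$, and call the resulting operators $\Sigma(u)$ and $\Sigma'(u)$. The zero of the symbol of $H$ cancels that of $\Upsilon_\pm$. Hence the symbols $s$ of $\Sigma$ satisfy
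\[
|\p_\eta^\alpha\p_\xi^\beta s|\lesssim\jb\eta^{C_{\alpha\beta}}|\eta|^{-|\alpha|}\jb\xi^{-|\beta|}.
\]
Those of $\Sigma'$ satisfy the same bounds with an extra factor $\jb\xi^{-1/2}$. Summing over dyadic $|\eta|$, we see that $\Sigma(f)$ and $\Sigma'(f)$ are pseudodifferential operators of orders $0$ and $-1/2$. The finitely many $S_{1,0}$ seminorms needed below are bounded by $\sum_\mu\jb\mu^{n_2}\|P_\mu f\|_{L^\infty}$, with $n_2$ absolute. We take $n_0\ge n_2+12$.

Define the modified energy
\[
\mathcal E=\|Y_K\|_{L^2}^2-\operatorname{Re}\jb{\Sigma(u)Y,Y}-\operatorname{Re}\jb{\Sigma'(u)\bar Y,Y}=E^2+O(\|u\|_WM^2).
\]
We differentiate it using \eqref{diag}, and using \eqref{Yeq} for $Y$. The linear flow cancels \eqref{cub}. The terms containing $\Sigma(\NN)$ or $\Sigma'(\NN)$ are acceptable by \eqref{L1}. The right side of \eqref{Yeq} also gives acceptable terms. What remains is bounded by
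\[
|\jb{(T_p^*\Sigma-\Sigma T_p)Y,Y}|+|\jb{(T_p^*\Sigma'+\Sigma'T_{\check p})\bar Y,Y}|,\qquad\check p(x,\xi)=p(x,-\xi).
\]
The principal symbols cancel in the first operator. In the second one, $p+\check p$ has order $1/2$ and $\Sigma'$ has order $-1/2$. Both are therefore $O(\|u\|_W^2)$ on $L^2$. Thus $d\mathcal E/dt$ is acceptable, and \eqref{en} follows.
\end{proof}

\section{Stability of the wave packet}\label{s6}

\subsection{The quadratic terms}
Let $|I|\le4T$, and let $I^*$ be the $T/2$ neighborhood of $I$. For $u$ on $I$, extended as a free wave, put
\begin{gather*}
[u]=\sup_{\lambda\le L}\lambda^{-1/2}|P_\lambda u|_{V^2},\qquad
\{u\}=[u]+\sup_{\lambda\le L}\lambda^{-1/2}\|P_\lambda u\|_{L^4(I^*\times\R^2)},\\
M_u=\sup_{t\in I}\big(\|u\|_\Xi+\|u\|_{H^{N-1}}\big).
\end{gather*}
For dyadic $\lambda_0,\lambda_1,\lambda_2\le L$ let $m=\prod_j\min(\lambda_j,1)$. Write $Q(u,u)=Q'+Q''$, where $Q''$ is the sum of $P_{\lambda_0}Q(P_{\lambda_1}u,P_{\lambda_2}u)$ over such triples with $m\le L/T$.

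\begin{lemma}\label{quad}
We have
\begin{equation}\label{q1}
[\II Q(u,u)]\lesssim L^C\{u\}^2+T^{-2}M_u^2.
\end{equation}
If $\lambda\le L$, and $\phi\in C_c^\infty(I)$ satisfies $|\p_t^j\phi|\lesssim_jT^{-j}$, then
\begin{equation}\label{q2}
\lambda^{-1/2}\Big\|\int\phi(t)e^{it\Lambda}P_\lambda Q'\,dt\Big\|_{L^2}\lesssim L^C[u]\{u\}+T^{-2}M_u^2.
\end{equation}
For all $\lambda$,
\begin{equation}\label{q3}
\lambda^{-1/2}\|P_\lambda Q''\|_{L^1L^2}\lesssim L^C\{u\}^2,\qquad\lambda^{-1/2}\|P_\lambda Q''\|_{L^1L^1}\lesssim L^CT^{1/2}M_u^2 .
\end{equation}
\end{lemma}

\begin{proof}
Inputs above $L$ are negligible by \eqref{tail}. Normalize the inputs as $z_j=\lambda_j^{-1/2}P_{\lambda_j}u$, and give the output the weight $\lambda_0^{-1/2}$. By \eqref{Qform}, each triple then has size $L^Cm^{1/2}$, up to multipliers that are bounded on all $L^p$. The two largest frequencies of a triple are comparable.

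For fixed $\lambda_0$, the sum of $m^{1/2}$ over the triples in $Q''$ is $O(L^CT^{-1/2})$. Hence \eqref{q3} follows from
\[
\|z_1z_2\|_{L^1L^2}\lesssim T^{1/2}\{u\}^2,\qquad\|z_1z_2\|_{L^1L^1}\lesssim TM_u^2.
\]

There are $O(\log^2T)$ triples with $m>L/T$. Test one of them against an atom $g$, and split all three factors at a small multiple of the modulation $m$. By \eqref{gap}, the product of the three low parts has zero integral. Up to conjugations, we are left with
\[
z_1^{hi}z_2\,g+z_1^{lo}z_2^{hi}g+z_1^{lo}z_2^{lo}g^{hi}.
\]
Put the high factor in $L^2_{t,x}$ and the others in $L^4_{t,x}$. By \eqref{str} and \eqref{mod}, $\|z_j^{lo}\|_{L^4(I^*\times\R^2)}\lesssim L^C\{u\}$, and the gain $m^{-1/2}$ cancels the size $m^{1/2}$.

The first two terms thus contribute $L^C[u]\{u\}$. The third contributes $L^C\{u\}^2$ on $I^*$. Outside $I^*$, the $L^2_{t,x}$ norm of $g^{hi}$ is $O(m^{-1/2}(mT)^{-n})$ for every $n$, which is negligible since $mT>L$. This proves \eqref{q1}. For \eqref{q2} we take $g=\phi(t)e^{-it\Lambda}g_0$. Then the same rapid bound for $g^{hi}$ holds on all of $\R$.
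\end{proof}

\subsection{The approximate solution}
In the rest of this section, $T=\tau_*\e^{-2}$. We take $\tau_*=\tau_0$ in case (i) and $\tau_*=\e^{-1/4}$ in case (ii). The next lemma is proved in the appendix.

\begin{lemma}\label{app}
The function $\tilde A$ is bounded in $\mathcal S$. In case \textup{(ii)} there is $A_+\in\mathcal S$ with $\|\tilde A(\tau)-A_+\|_{L^2}\lesssim\jb\tau^{-1/2}$.

There is a function $u_a=u_1+u_2$, defined for $\tau$ in a neighborhood of fixed size of $[0,\tau_*]$, with frequencies $|\xi|\le K_*$, such that
\[
u_1=2\e\big(\chi(\e^{1/2}D_X)A\big)(\tau,X)e^{i\theta}.
\]
Its residual $\rho=(\p_t+i\Lambda)u_a-\NN(u_a)$ and its two parts satisfy
\begin{gather*}
\|u_1\|_W\lesssim\e\jb\tau^{-1},\qquad\|u_2\|_W\lesssim\e^2\jb\tau^{-3/2},\qquad\|u_2\|_{\XX^{N+1}}\lesssim\e^{1/2},\\
\|\p_t^j(e^{it\Lambda}u_1)\|_{L^2}\lesssim_j\e^{2j},\qquad\|(\p_t+i\Lambda)u_1\|_{L^1L^2}\lesssim1,\qquad\|\rho\|_{\XX^{-1}}\lesssim\e^{5/2}.
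\end{gather*}
In case \textup{(i)}, one can replace $A$ in $u_1$ by $A+\e A_1$, with $A_1$ bounded in $H^\infty$, and modify $u_2$, so that in addition $\|\rho\|_{\XX^{-1}}\lesssim\e^{7/2}$.
\end{lemma}

\subsection{The error estimate}
\begin{proposition}\label{stab}
Let $\e^2\le\delta\le\e^{1/4}$ and $w=u-u_a$. Assume that
\[
\|w(0)\|_{\XX^{N+1}}+T\sup_t\|\rho\|_{\XX^{-1}}\lesssim\delta.
\]
Then the solution exists on $[0,T]$, and $\|w(t)\|_{\XX^{N-1}}+E(t)\lesssim\delta$ there.
\end{proposition}

\begin{proof}
On an interval $I$ define
\[
\sS^2=\sum_{\lambda\le16K}\lambda^{-1}\|P_\lambda w\|_{V^2}^2+\sup_IE^2,\qquad\sY=\sup_{\lambda\le L}\lambda^{-1/2}\|P_\lambda w\|_{V^2}.
\]
Since $\Pi_{K_*}u=\Pi_{K_*}w$, \eqref{Eeq} gives $\sup_I\|w\|_{\XX^{N-1}}\lesssim\sS$, and $\sS\lesssim\delta$ at $t=0$. We make the bootstrap assumption $\sS+\sY\le\e^{1/5}$ on $[0,t_*]\subset[0,T]$. By \eqref{tail} and \eqref{str}, the norm of $w$ in $L^2W\cap L^\infty W$ is $o(1)$ as $\e\to0$.

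Let $\beta>0$ be a small constant. Divide $[0,t_*]$ into $O(\beta^{-2})$ intervals $I$ on which
\[
\|u_1\|_{L^2W}^2+\|u_2\|_{L^1W}\le\beta^2 .
\]
We work on one such interval. Implicit constants do not depend on $\beta$, while the $o(1)$ terms may. The equation for $w$ is
\begin{equation}\label{weq}
(\p_t+i\Lambda)w=2Q(u_1,w)+Q(w,w)+\mathcal R,
\end{equation}
where $\mathcal R=2Q(u_2,w)+\NN_{\ge3}(u)-\NN_{\ge3}(u_a)-\rho$. By \eqref{Qform} and \eqref{lip},
\begin{equation}\label{Rest}
\|\mathcal R\|_{L^1\XX^{-1}}\lesssim(\beta^2+o(1))\sS+\delta .
\end{equation}

\emph{Step 1: the linear term.} We claim that
\begin{equation}\label{lin}
\begin{gathered}
\Big(\sum_{\lambda\le16K}\lambda^{-1}|P_\lambda\II Q(u_1,w)|_{V^2}^2\Big)^{1/2}\lesssim(\beta^{1/2}+o(1))(\sS+\delta),\\
[\II Q(u_1,w)]\lesssim L^C(\sS+\delta).
\end{gathered}
\end{equation}
Let $u_I$ be $u_1$ multiplied by a smooth time cutoff that equals $1$ on $I$ and varies on the scale $\beta^2\e^{-2}$. Then
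\[
\|u_I\|_{L^2W}\lesssim\beta,\qquad\|(\p_t+i\Lambda)u_I\|_{L^1L^2}\lesssim1.
\]
By Lemma \ref{app}, the part of $u_I$ at modulation above $\e^{1.9}$ is $O(\e^n)$ in $L^1W$ for every $n$. We use \eqref{dual} with $u_I$ in place of $u_1$. Fix $\mu_0\ll|k|$ such that $\Lambda'(2\mu_0)>|c|$.

Suppose first that both $w$ and the output have frequencies above $\mu_0$. Then the phase is bounded below. Split $w$ and the atom $g$ at a small fixed modulation. The term with two low parts is negligible by \eqref{gap}. By \eqref{lip} and \eqref{mod},
\[
\|P_\lambda w^{hi}\|_{L^2L^2}\lesssim\|P_\lambda(\p_t+i\Lambda)w\|_{L^2(I;L^2)}\lesssim\jb\lambda(\sS+\delta),\qquad\|g^{hi}\|_{L^2L^2}\lesssim1 .
\]
Put $u_I$ in $L^2L^\infty$ and the remaining factor in $L^\infty L^2$. At output frequency $\lambda$ this gives $\jb\lambda^C(\beta+o(1))(\sS+\delta)$.

In the other cases, either $w$ or the output has frequency $\mu\le\mu_0$, and the other one has frequency near $\pm k$. After dualizing the $\ell^2$ sum and dividing by $\sS$, both cases reduce, up to conjugations, to
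\[
\sum_{\mu\le\mu_0}\mu^{1/2}\iint z_\mu\,\tilde u\,y\,dx\,dt,\qquad\sum_\mu\|z_\mu\|_{V^2}^2+\|y\|_{V^2}^2\lesssim1 .
\]
Here $z_\mu$ has frequency $\mu$, and $\tilde u=m_1(D)u_I$. By Bernstein's inequality, the terms with $\mu\le\e^{1.8}$ contribute $O(T\e^{2.7})=o(1)$.

For larger $\mu$, split $z_\mu$ and $y$ at a small multiple of the modulation $\mu$. The terms with two low parts are again negligible. By orthogonality in $x$ and \eqref{mod},
\[
\Big\|\sum_\mu\mu^{1/2}z_\mu^{hi}\Big\|_{L^2L^2}\lesssim1,
\]
so the terms $z_\mu^{hi}\tilde uy$ contribute $O(\beta)$. The terms $z_\mu^{lo}\tilde uy^{hi}$ contribute at most a constant times $\sum_\mu\|z_\mu^{lo}\tilde u\|_{L^2L^2}$. We show that
\begin{equation}\label{bil}
\|z_\mu^{lo}\tilde u\|_{L^2L^2}\lesssim\min(\beta,\mu^{1/4}),
\end{equation}
which sums to $O(\beta^{1/2})$.

The bound by $\beta$ is H\"older's inequality. For the other bound, consider two free waves of unit $L^2$ norm with frequencies $|\eta|\approx\mu$ and $\xi-\eta$ near $k$. The radial derivative of $\Lambda(\eta)+\Lambda(\xi-\eta)$ in $\eta$ is bounded below, because $\Lambda'(2\mu_0)>|c|$. By Plancherel's theorem and Cauchy--Schwarz, their product is $O(\mu^{1/2})$ in $L^2_{t,x}$. By Duhamel's formula, we may replace the second wave by $\tilde u$.

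Now divide $\R$ into $O(\mu^{-1/2})$ intervals on which the profile of $z_\mu^{lo}$ oscillates by at most $\mu^{1/4}$. Freeze the profile on each of them. The frozen waves contribute $O(\mu^{-1/4}\mu^{1/2})$, and the error contributes $O(\mu^{1/4}\beta)$. This proves \eqref{bil}, and hence \eqref{lin}.

\emph{Step 2: closing the bootstrap.} By \eqref{str}, $\{w\}\lesssim L^C\sY$. Thus \eqref{q1} bounds the contribution of $Q(w,w)$ to both $\sS$ and $\sY$ by $L^C\sY^2+o(1)\sS$. In the $\ell^2$ sum, we use \eqref{q1} for $\lambda\ge T^{-10}$ and \eqref{lip} for smaller $\lambda$.

In \eqref{en} we have $M\lesssim\sS$ and $\|u\|_{L^2W}\lesssim\beta+o(1)$, as well as
\[
\int_I\|u\|_W^4\,dt\lesssim(\e^2+\sS^2)(\beta+o(1))^2.
\]
Let $\sS_0$ be the value of $\sS$ at the left end of $I$. Together with \eqref{Rest} and \eqref{lin}, these bounds give
\[
\sS\lesssim\sS_0+\delta+(\beta^{1/2}+o(1))\sS+L^C\sY^2,\qquad\sY\lesssim L^C(\sS+\delta+\sY^2).
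\]
Since $L^C\sY=o(1)$, we get $\sY\lesssim L^C(\sS+\delta)$. For $\beta$ small, it follows that $\sS\lesssim\sS_0+\delta$.

The number of intervals does not depend on $\e$. Hence $\sS\lesssim\delta$ and $\sY\lesssim L^C\delta$ on $[0,t_*]$, which improves the bootstrap assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(i)}]
Proposition \ref{stab} with $\delta=\e^{1/2}$ gives \eqref{fin}. For the last assertion, use the refined $u_a$ of Lemma \ref{app}. By density, choose $(h_0,\psi_0)\in H^\infty$ with $\|u_0-u_a(0)\|_{\XX^{N+1}}\le\e^{3/2}$, and take $\delta=\e^{3/2}$. Then $\|w\|_{L^\infty}\lesssim\e^{3/2}$, while $u_a=2\e Ae^{i\theta}+O_{L^\infty}(\e^2)$.
\end{proof}

\section{Global existence and scattering}\label{s7}

We now prove part (ii). Let $f=e^{it\Lambda}u$ and $\kappa=10^{-3}$. Put
\[
T_j=2^j\e^{-9/4},\qquad L_j=T_j^\vartheta,\qquad I_j=[T_j,2T_j].
\]
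Let $f_+$ be the packet $2\e(\chi(\e^{1/2}D_X)A_+)(\e x)e^{ik\cdot x}$. A Taylor expansion of $\Lambda$ at $k$ shows that
\begin{equation}\label{prof}
\|e^{it\Lambda}u_1-2\e\tilde A(\tau,\e x)e^{ik\cdot x}\|_{L^2}\lesssim\e\jb\tau .
\end{equation}
Apply Proposition \ref{stab} with $\delta=\e^{1/4}$. The solution exists on $[0,T_0]$, and
\begin{equation}\label{start}
E(T_0)\lesssim\e^{1/4},\qquad\|f(T_0)-f_+\|_\Xi\lesssim\e^{1/8}=T_0^{-1/18}.
\end{equation}

\subsection{One dyadic interval}
For a profile $G$, define
\[
\|G\|_j=\sup_{\lambda\le L_j}\lambda^{-1/2}\|e^{-it\Lambda}P_\lambda G\|_{L^4_{t,x}\cap L_t^2L_x^\infty\cap L^\infty_{t,x}([T_j/2,8T_j]\times\R^2)}.
\]
By \eqref{str}, $\|G\|_j\lesssim L_j^C\|G\|_\Xi$. By H\"older's inequality,
\begin{equation}\label{int}
\|G\|_j\lesssim\varsigma+\varsigma^{1/2}\|G\|_\Xi^{1/2},\qquad
\varsigma=T_j^{1/2}\sup_{\lambda\le L_j,\ t\ge T_j/2}\lambda^{-1/2}\|e^{-it\Lambda}P_\lambda G\|_{L^\infty}.
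\end{equation}

\begin{lemma}\label{block}
Assume that $E(T_j)\le1/2$, that $\|f(T_j)\|_\Xi\le\|f_+\|_\Xi+1$, and that $\|f(T_j)\|_j\le n$ for some $n\in[T_j^{-1},T_j^{-\kappa}]$. Then the solution extends to $I_j$. On this interval, with $T=T_j$,
\[
\{u\}+\|u\|_{L^2W\cap L^\infty W}\lesssim L_j^Cn,\qquad[u]\lesssim L_j^Cn^2,\qquad E^2\le E(T_j)^2+O(L_j^Cn).
\]
\end{lemma}
\begin{proof}
Assume that $[u]\le n$ and $E\le1$ on $[T_j,t_*]$. Then $M_u\lesssim1$. Apply \eqref{str} to $u-e^{-it\Lambda}f(T_j)$ and use \eqref{tail}. This gives the first bound. The second follows from \eqref{q1} for $Q(u,u)$ and from \eqref{lip} for $\NN_{\ge3}$. The third follows from \eqref{en}. The last two bounds improve the assumptions.
\end{proof}

\subsection{The averaged profile}
Fix $\varrho\in C_c^\infty(1,2)$ with $\varrho\ge0$ and $\int\varrho=1$, and let
\[
\mathsf F_j=T_j^{-1}\int\varrho(t/T_j)f(t)\,dt.
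\]
We prove by induction that Lemma \ref{block} applies on $I_j$ with $n=T_j^{-\kappa}$.

By \eqref{disp} and \eqref{int}, $\|f_+\|_j\lesssim(\e^2T_j)^{-1/4}\le T_0^{-1/36}$. By \eqref{start}, the lemma applies on $I_0$, even with $n=T_0^{-1/40}$. Hence
\[
\|\mathsf F_0-f_+\|_\Xi\lesssim T_0^{-1/36},\qquad\|\mathsf F_0\|_j\lesssim L_j^CT_0^{-1/36}.
\]
On the other hand, Duhamel's formula, \eqref{disp}, \eqref{L1} and $\|u_0\|_{L^1}\le T_0$ give, for $t\ge4T_0$,
\[
\lambda^{-1/2}\|e^{-it\Lambda}P_\lambda\mathsf F_0\|_{L^\infty}\lesssim\jb\lambda^CT_0\,t^{-3/4}.
\]
We use the first bound when $T_j\le T_0^{16}$, and the second with \eqref{int} otherwise. In both cases
\begin{equation}\label{F0}
\|\mathsf F_0\|_j\lesssim L_j^CT_j^{-1/576}.
\end{equation}

Suppose now that the lemma has been applied on $I_0,\dots,I_{j-1}$. Then
\begin{equation}\label{last}
\|f(T_j)-\mathsf F_{j-1}\|_\Xi\lesssim L_j^CT_j^{-2\kappa}.
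\end{equation}
Here and below, frequencies above the cutoff $L$ are covered by \eqref{tail}. For $i\le j-2$,
\[
\mathsf F_{i+1}-\mathsf F_i=\int\phi_i(t)e^{it\Lambda}\NN(u)\,dt=G_i'+G_i'',
\]
where $\phi_i\in C_c^\infty(T_i,4T_i)$ is smooth on the scale $T_i$, and $G''_i$ is the contribution of $Q''$. We apply Lemma \ref{quad} on $I_i\cup I_{i+1}$ with $T=T_i$. On this interval
\[
\{u\}\lesssim L_i^CT_i^{-\kappa},\qquad[u]\lesssim L_i^CT_i^{-2\kappa}.
\]

We bound $Q'$ by \eqref{q2}. We put the explicit term \eqref{N3} in $L^{4/3}_{t,x}$, which costs $L_i^C\{u\}^3$, and use the dual Strichartz estimate. We bound $\NN_{\ge4}$ by \eqref{lip}, which costs $L_i^C\int\|u\|_W^3\,dt$. With \eqref{q3}, we obtain
\begin{equation}\label{G1}
\|G_i'\|_\Xi\lesssim L_i^CT_i^{-3\kappa},\qquad\|G_i''\|_\Xi\lesssim L_i^CT_i^{-2\kappa}.
\end{equation}
If $i\le j-4$, then \eqref{disp}, \eqref{L1} and \eqref{q3} bound the quantity $\varsigma$ in \eqref{int}:
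\begin{equation}\label{G2}
\varsigma(G_i')\lesssim L_j^CT_iT_j^{-1/2},\qquad\varsigma(G''_i)\lesssim L_j^CT_i^{1/2}T_j^{-1/2}.
\end{equation}
For $G_i'$ we use \eqref{G2} if $T_i\le T_j^{0.45}$, and \eqref{G1} otherwise. For $G_i''$ we do the same with the threshold $T_j^{0.9}$. Therefore
\[
\sum_{i\le j-2}\|\mathsf F_{i+1}-\mathsf F_i\|_j\lesssim L_j^C\big(T_j^{-1/40}+T_j^{-1.35\kappa}+T_j^{-1.8\kappa}\big).
\]
Combining this with \eqref{F0} and \eqref{last}, we get $\|f(T_j)\|_j\le T_j^{-\kappa}$ when $\vartheta$ and $\e$ are small.

The increments of $E^2$ and of $\|f\|_\Xi$ given by Lemma \ref{block} have total sum $O(T_0^{-\kappa/2})$. So the other two hypotheses of the lemma also hold at $T_j$. This completes the induction, and the solution is global.

\begin{proof}[Proof of Theorem \ref{main}\textup{(ii)}]
By Lemma \ref{block}, $\|f(t)-f(T_j)\|_\Xi\lesssim T_j^{-\kappa}$ for all $t\ge T_j$, and $f$ is bounded in $H^{N-1}$. By interpolation, $f(t)$ converges in $H^{N-2}$.

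For $t\ge T_0$, the bound \eqref{glob} follows in the same way from \eqref{start} and from $\|\tilde A(\tau)-A_+\|_{L^2}\lesssim\e^{1/8}$. For $t\le T_0$, it follows from Proposition \ref{stab} and \eqref{prof}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The nonlinearity in \eqref{DS} is $\mathfrak m(D)(|A|^2)A$, with a bounded multiplier $\mathfrak m$. It is therefore a bounded trilinear map from $L^4_{\tau,X}$ to $L^{4/3}_{\tau,X}$, and (a) follows by contraction. Sums of many widely separated small bumps give such data with arbitrarily large $L^2$ norm. The energy of the water wave is $2\|A_0\|_{L^2}^2+o(1)$.

For (b), as $k_1\to0$ we have
\begin{gather*}
\p_1^2\Lambda(k)\sim-k_1,\qquad\p_2^2\Lambda(k)\sim k_1^{-1},\qquad1-|c|^2\sim k_1^2,\\
\omega_0\sim k_1,\qquad|b|\sim\frac{3k_1}2,\qquad\nu\sim\frac9{4k_1}.
\end{gather*}
Rescale as in the statement, up to factors tending to $1$, so that $\DD=-\frac12\Box$ with $\Box=\p_1^2-\p_2^2$. The multiplier then converges uniformly to that of
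\[
i\p_\tau q-\tfrac12\Box q=-\tfrac94\big(\Box\Delta^{-1}|q|^2\big)q .
\]
After reversing and rescaling time and rescaling $q$, this is the defocusing DS-II equation $i\p_\tau q+\Box q=2(\Box\Delta^{-1}|q|^2)q$. By \cite{NRT}, every $L^2$ datum for it has a solution in $C(\R;L^2)\cap L^4(\R\times\R^2)$. Divide time into finitely many intervals on which this $L^4$ norm is small. On each of them, the Strichartz estimate shows that the solution persists under a uniformly small change of the multiplier.
\end{proof}

\section*{Appendix: Proof of Lemma \ref{app}}

\noindent\emph{Bounds for the envelope.} The matrix $\nabla^2\Lambda(k)$ is invertible, so $e^{i\tau\DD}$ satisfies the usual dispersive and Strichartz estimates. The operators $\nabla$ and $e^{i\tau\DD}Xe^{-i\tau\DD}$ commute with $i\p_\tau+\DD$. They obey the Leibniz rule, up to signs, on the trilinear form $\mathfrak m(D)(f\bar g)h$.

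Divide $J$ into finitely many intervals on which $\|A\|_{L^4}$ is small. By induction, any product of these operators applied to $A$ is bounded in $L^\infty L^2\cap L^4$. Thus $\tilde A$ is bounded in $\mathcal S$, and
\[
\|\p^\alpha A\|_{L^p}\lesssim\jb\tau^{-1+2/p}\qquad(p\ge2).
\]
Using $L^8$ and Bernstein's inequality, we see that multipliers of order zero applied to $|A|^2$ are $O(\jb\tau^{-3/2})$ in $W$. In particular $\|\p_\tau\tilde A\|_{L^2}\lesssim\jb\tau^{-3/2}$. All $\tau$ derivatives of $A$ are bounded in $H^\infty$. The local theory extends $A$ slightly beyond $J$.

\smallskip
\noindent\emph{The expansion.} Let $u_1=2\e Ae^{i\theta}$. It corresponds to $h=\e Ae^{i\theta}+\mathrm{c.c.}$ and $\psi=-i\omega_0^{-1}\e Ae^{i\theta}+\mathrm{c.c.}+O(\e^2)$. We add to $(h,\psi)$ the terms
\[
(\e^2h_*,\ \e\Phi)(\tau,X)+\Big[\e^2\big(p_2,\,-i\omega_0^{-1}q_2\big)A^2e^{2i\theta}+\mathrm{c.c.}\Big].
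\]
Let $\Lambda_2=\Lambda(2k)^2=4\omega_0^2/(1+\sigma^2)$. By \eqref{N2}, the second harmonic vanishes at order $\e^2$ if
\[
2\omega_0^2p_2=\Lambda_2q_2+2|k|^2-\Lambda_2\omega_0^2,\qquad2q_2=p_2+\frac{|k|^2+\omega_0^4}{2\omega_0^2}.
\]
This gives
\[
p_2=\frac{|k|(3-\sigma^2)}{2\sigma^3},\qquad q_2=\frac{|k|(3+\sigma^4)}{4\sigma^3}.
\]
The zero harmonic vanishes at order $\e^3$ in the equation for $h$, and at order $\e^2$ in the equation for $\psi$, if
\begin{equation}\label{mean}
c\cdot\nabla h_*=\Delta\Phi+\frac2{\omega_0}k\cdot\nabla|A|^2,\qquad h_*=c\cdot\nabla\Phi-\gamma|A|^2 .\tag{A.1}
\end{equation}
By \eqref{N2} and \eqref{N3}, the first harmonic of \eqref{diag} vanishes at order $\e^3$ if
\[
i\p_\tau A+\DD A=\Big(k\cdot\nabla\Phi+\frac{\omega_0\gamma}2h_*+\nu_0|A|^2\Big)A,
\]
where
\begin{align*}
2\omega_0\nu_0&=(|k|^2+\omega_0^4)p_2+2(2|k|^2-\omega_0^2\Lambda_2)q_2-2\omega_0^2(|k|^2-\omega_0^2\Lambda_2)\\
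&=|k|^3\,\frac{9-10\sigma^2+9\sigma^4}{2\sigma^3}.
\end{align*}
Eliminating $h_*$ gives exactly \eqref{DS}.

The other terms of order $\e^3$ in \eqref{diag} lie in the harmonics $e^{ij\theta}$ with $j=-1,\pm2,\pm3$. They are at least quadratic in $A$. For these $j$ we have $\Lambda(jk)\ne j\omega_0$, by strict concavity. We remove them by adding correctors of size $\e^3$, obtained by dividing by $i(\Lambda(jk)-j\omega_0)$. Let $u_2$ be the sum of all the added terms. Finally, we apply $\chi(\e^{1/2}D_X)$ to each envelope, which changes $u_a$ and $\rho$ by $O(\e^n)$ for every $n$.

\smallskip
\noindent\emph{The estimates.} A function $g(X)$ of frequency $O(1)$ in $X$ gains a factor $\e^{-1}$ in $L^2_x$ and a factor $\e^{-3/2}$ in $\dot H_x^{-1/2}$. The zero harmonic of $u_2$ is $\e^2$ times a bounded multiplier of $|A|^2$, so it is $O(\e^{1/2})$ in $\XX^{N+1}$.

In the residual, the nonzero harmonics of the terms of degree at most three are $O(\e^3)$ in $L^2$. The zero harmonic is $\e^4$ times a function that is bounded in $\dot H^{-1/2}_X$. Indeed, each of its terms is either a bounded multiplier of $\p_\tau|A|^2\in L^1\cap H^\infty$, or carries a derivative on a function that is bounded in $H^\infty$. The terms $\NN_{\ge4}(u_a)$ are $O(\e^3)$ in $\XX^{-1}$ by \eqref{lip}. Thus $\|\rho\|_{\XX^{-1}}\lesssim\e^{5/2}$.

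The remaining bounds follow from the decay of $A$ and the Taylor expansion of $\Lambda$ at $k$. In particular,
\[
\|(\p_t+i\Lambda)u_1\|_{L^2}\lesssim\e^2\jb\tau^{-3/2}+\e^3 .
\]

\smallskip
\noindent\emph{One more order in case \textup{(i)}.} Replace $(A,h_*,\Phi)$ by $(A+\e A_1,\ h_*+\e h_{*1},\ \Phi+\e\Phi_1)$. The next order of the zero harmonic is the linearization of \eqref{mean}. Its sources are $\p_\tau h_*$ and a divergence in the first equation, $\p_\tau\Phi$ in the second, and differential quadratic expressions in $A$.

By \eqref{DS}, $\p_\tau|A|^2$ is the divergence of a quadratic expression in $A$ and $\nabla A$. Hence $h_{*1}$ and $\nabla\Phi_1$ are degree zero multipliers applied to $\operatorname{Re}(\bar AA_1)$ and to differential quadratic expressions in $A$. The first harmonic at order $\e^4$ is then the linearization of \eqref{DS} for $A_1$, with a source that is bounded in $H^\infty$. We solve it on the compact time interval with $A_1(0)=0$.

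The other harmonics at order $\e^4$, including those of $\NN_4$, are removed by division as before. The preceding estimate of the residual now gains a factor $\e$, with \eqref{lip} applied to $\NN_{\ge5}$. \qed

\end{document}
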